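\documentclass[final]{siamart190516}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{mathtools}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}

\newsiamremark{remark}{Remark}
\newsiamremark{example}{Example}

\title{The complexity of the Hessenberg eigenvalue problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Dense eigensolvers first reduce a matrix to Hessenberg form and then iterate on the reduced matrix. For symmetric, unitary and companion matrices the iteration takes quadratic time. For a general Hessenberg matrix, determinants and linear systems also take quadratic time, but no eigensolver is known that is faster than matrix multiplication. We prove that this gap is inherent. The characteristic polynomial of a Hessenberg matrix has the same exponent as matrix multiplication. Computing the eigenvalues to high accuracy, with branching and square roots allowed, has the same exponent as multiplying matrices to high accuracy. At inverse polynomial accuracy, and in the bit model, even the spectral radius is as hard as finding a triangle in a graph. All three lower bounds hold for real $N\times N$ matrices within distance $N^{-2}$ of the cyclic shift. The proofs rest on an encoding of a triple matrix product in the values of a characteristic polynomial at roots of unity, and on a version of the Baur--Strassen theorem for approximate algorithms.
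\end{abstract}

\section{Introduction}

Nearly every dense eigensolver in use works in two stages. The matrix is brought to upper Hessenberg form by a unitary similarity, and the eigenvalues of the reduced matrix are then found by the QR algorithm of Francis \cite{francis}. The first stage pays off because Hessenberg matrices are cheap to work with. A QR step, a linear system and a determinant each cost $O(N^2)$ operations for a matrix of order $N$ \cite{wilkinson}. However, the number of QR steps grows in proportion to $N$, so the second stage is cubic like the first.

For several classes of matrices this factor $N$ has been removed. The symmetric tridiagonal QR algorithm takes quadratic time, and Bini and Pan \cite{binipan} reduced the number of arithmetic operations to a nearly linear one. Gragg \cite{gragg} gave a quadratic QR algorithm for unitary Hessenberg matrices. Aurentz, Mach, Vandebril and Watkins \cite{amvw} gave one for companion matrices that is also backward stable. In these cases, once the condensed form is known, the eigenvalues cost no more than writing down a dense matrix.

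For general Hessenberg matrices, all progress on the exponent has come from methods that ignore the Hessenberg form. Let $\omega$ be the exponent of matrix multiplication. Keller-Gehrig \cite{kg} computed the characteristic polynomial of any matrix with exponent $\omega$, and Neiger and Pernet \cite{np} removed the logarithmic overhead from his bound. Pan and Chen \cite{panchen} showed that the dependence of the eigenproblem on the accuracy $\epsilon$ can be confined to a term of order $N\log\log(1/\epsilon)$, up to logarithmic factors in $N$. Banks, Garza-Vargas, Kulkarni and Srivastava \cite{bgks} obtained a backward stable diagonalization in nearly matrix multiplication time.

The known lower bounds do not say whether the Hessenberg form could help. Baur and Strassen \cite{bs} proved that the determinant, and hence the characteristic polynomial, of a general matrix is as hard as matrix multiplication. B\"urgisser, Karpinski and Lickteig \cite{bkl} proved such results for other problems of linear algebra, allowing exact algorithms that branch. Musco, Netrapalli, Sidford, Ubaru and Woodruff \cite{musco} showed that accurate spectral information on a symmetric matrix is as hard to obtain as a triangle in a graph. These arguments cannot be restricted to Hessenberg matrices, whose determinants are cheap and which are tridiagonal when symmetric. They are compatible with all the difficulty lying in the first stage, as it does in the symmetric case. To our knowledge, no lower bound for the second stage was known beyond the cost of reading the input.

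In this paper we determine the complexity of the second stage relative to matrix multiplication. More precisely, we prove three results.
\begin{enumerate}
\item An algorithm that computes the characteristic polynomial of a Hessenberg matrix of order $6n$ in $L$ operations yields one that multiplies $n\times n$ matrices in $O(L+n^2)$ operations. The exponent of the former problem is exactly $\omega$.
\item Computing the eigenvalues of a Hessenberg matrix with backward error $2^{-\mathrm{poly}(N)}$ has exactly the same exponent as multiplying matrices with error $2^{-\mathrm{poly}(N)}$. The eigensolver may branch and take square roots, and it need not return any eigenvectors.
\item In the bit model, eigenvalues with backward error $N^{-12}$ suffice to count the triangles in a graph with $N/6$ vertices. Deciding whether a Hessenberg matrix has spectral radius less than one suffices to detect a triangle.
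\end{enumerate}
The hard instances are real and lie within $N^{-2}$ of the cyclic shift, so they are nearly orthogonal and have simple eigenvalues. These results are reductions. They do not give an unconditional superquadratic lower bound, and in view of the first one such a bound would be a bound for matrix multiplication itself.

Two obstacles have to be overcome. The first is that a dense matrix product must be placed inside a matrix with a single subdiagonal, in a way that survives perturbations. The second is that eigensolvers are approximate, whereas the argument of Baur and Strassen differentiates the output of an algorithm, and a good approximation can have bad derivatives. We show that this cannot happen at every input when the algorithm is short.

The paper is organized as follows. Section~\ref{sec:hess} constructs the hard matrices and collects two perturbation bounds. Section~\ref{sec:diff} explains how to differentiate an approximate algorithm. Section~\ref{sec:arith} proves the first two results, and Section~\ref{sec:bit} proves the third. Section~\ref{sec:conc} lists what remains open.

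\section{Hessenberg matrices near the cyclic shift}
\label{sec:hess}

We first describe the encoding, and then show that it can be read back from a perturbed matrix. Throughout, $\norm{\cdot}$ is the spectral norm and $p_H(x)=\det(xI-H)$. We write $S_\ell$ for the $\ell\times\ell$ matrix with ones on the subdiagonal and zeros elsewhere, and
\[
Z=S_N+e_1e_N^T
\]
for the cyclic shift of order $N$. It is orthogonal, and $p_Z(x)=x^N-1$. We denote by $\Hs_N$ the set of real upper Hessenberg matrices $H$ with $\norm{H-Z}\le N^{-2}$.

\subsection{Definition and properties of the encoding}

Let $H$ be upper Hessenberg, and let $P_j$ be the characteristic polynomial of its leading $j\times j$ submatrix. Expansion along the last column gives the classical recurrence \cite{wilkinson}
\begin{equation}\label{eq:rec}
P_0=1,\qquad P_j=xP_{j-1}-\sum_{i=1}^{j}g_{ij}P_{i-1},\qquad g_{ij}=h_{ij}\prod_{l=i}^{j-1}h_{l+1,l}.
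\end{equation}
The sum lets a block of $H$ act on a group of consecutive $P_j$ as a matrix acts on a vector, so three blocks in a row produce a triple product. The term $xP_{j-1}$ interferes with this. We cancel its effect at the $n$ solutions of $\xi^n=-1$, which we call the \emph{nodes}, by means of displacement operators in the sense of Kailath, Kung and Morf \cite{kkm}.

Let $v(x)=[1,x,\dots,x^{n-1}]^T$ and $\Gamma=S_n^T-e_ne_1^T$. The matrix $\Gamma$ is orthogonal, and at every node $\xi$ we have
\begin{equation}\label{eq:gamma}
\Gamma v(\xi)=\xi v(\xi),\qquad v(\xi)^*\Gamma=\xi v(\xi)^*.
\end{equation}
The $n$ vectors $v(\xi)$ are mutually orthogonal and have norm $\sqrt n$.

\begin{definition}\label{def:enc}
Let $A,B,C\in\R^{n\times n}$ and $N=6n$. With $n\times n$ blocks, set
\[
\hat A=\begin{bmatrix}A\\0\end{bmatrix},\qquad
J=\begin{bmatrix}I\\I\end{bmatrix},\qquad
\hat C=\begin{bmatrix}0&C\end{bmatrix},
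\]
and
\[
X_1=\hat A-S_{2n}\hat A\Gamma,\qquad X_2=JBJ^T,\qquad X_3=\hat C-\Gamma\hat CS_{2n}.
\]
Split the indices $0,\dots,N$ into five consecutive groups of sizes $n,2n,2n,n,1$. Let $K$ be the matrix with these row and column indices that has $X_1,X_2,X_3$ in the block positions $(2,1),(3,2),(4,3)$ and zeros elsewhere. We define
\[
H(A,B,C)=Z+E,\qquad E_{ij}=-K_{j,i-1}\quad(1\le i,j\le N).
\]
\end{definition}

\begin{theorem}\label{thm:enc}
The matrix $H=H(A,B,C)$ has the following properties.
\begin{enumerate}
\item It is upper Hessenberg, it can be formed with $O(n^2)$ additions and subtractions, and $\norm{H-Z}\le2\max\{\norm A,\norm B,\norm C\}$.
\item At every node, $p_H(\xi)=-v(\xi)^*CBA\,v(\xi)$. Consequently
\begin{equation}\label{eq:trace}
\sum_{\xi^n=-1}p_H(\xi)=-n\tr(CBA).
\end{equation}
\item For real $\alpha$, the matrix $H-\alpha e_1(e_{5n}+e_N)^T$ has characteristic polynomial $p_H(x)+\alpha(x^n+1)$.
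\end{enumerate}
\end{theorem}

\begin{proof}
We take the three items in turn.
\begin{enumerate}
\item Since $K$ is strictly lower triangular, $E$ is upper triangular. The blocks $-X_k^T$ occupy disjoint rows and disjoint columns of $E$, so $\norm E=\max_k\norm{X_k}$. The bound follows from $\norm{S_{2n}}=\norm\Gamma=1$ and $\norm J=\sqrt2$.

\item The subdiagonal of $H$ consists of ones, so \eqref{eq:rec} becomes
\begin{equation}\label{eq:recK}
P_j=xP_{j-1}+\sum_{u<j}K_{ju}P_u\quad(1\le j<N),\qquad P_N=xP_{N-1}-1.
\end{equation}
Fix a node $\xi$ and write $v=v(\xi)$. For $k=1,\dots,4$, let $\pi_k$ be the vector of the values $P_j(\xi)$ with $j$ in the $k$th group, and let $\beta_k$ be $\xi$ times its last entry. With $S$ the shift of the appropriate order, \eqref{eq:recK} reads
\[
\pi_1=v,\qquad (I-\xi S)\pi_{k+1}=\beta_ke_1+X_k\pi_k,\qquad p_H(\xi)=\beta_4-1.
\]
For the shift of order $\ell$, the first column of $(I-\xi S)^{-1}$ is $[1,\xi,\dots,\xi^{\ell-1}]^T$ and its last row is $[\xi^{\ell-1},\dots,\xi,1]$. Since $\xi^n=-1$, it follows that
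\begin{equation}\label{eq:cancel}
\begin{gathered}
J^T(I-\xi S_{2n})^{-1}e_1=0,\qquad e_{2n}^T(I-\xi S_{2n})^{-1}J=0,\\
\xi e_n^T(I-\xi S_n)^{-1}=-v^*.
\end{gathered}
\end{equation}
Moreover, \eqref{eq:gamma} gives
\[
X_1v=(I-\xi S_{2n})\hat Av,\qquad v^*X_3=v^*\hat C(I-\xi S_{2n}).
\]

We now follow the recurrence. We have $\beta_1=\xi^n=-1$, and hence
\[
\pi_2=-(I-\xi S_{2n})^{-1}e_1+\hat Av.
\]
The last row of $\hat A$ is zero, so $\beta_2=-\xi^{2n}=-1$. The first identity in \eqref{eq:cancel} gives $X_2\pi_2=JBAv$, and therefore
\[
(I-\xi S_{2n})\pi_3=-e_1+JBAv.
\]
The second identity in \eqref{eq:cancel} gives $\beta_3=-1$. By the third,
\[
\beta_4=-v^*(-e_1+X_3\pi_3)=1-v^*\hat C(-e_1+JBAv)=1-v^*CBAv,
\]
where we used $\hat Ce_1=0$ and $\hat CJ=C$. This is the stated value of $p_H(\xi)$. Summing it over the nodes gives \eqref{eq:trace}, because $\sum_\xi v(\xi)v(\xi)^*=nI$.

\item The modification adds $\alpha$ to the right-hand sides of \eqref{eq:recK} for $j=5n$ and $j=N$. The columns of $K$ with index at least $5n$ are zero. Hence the first change reaches $P_N$ only through $n$ multiplications by $x$.
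\end{enumerate}
\end{proof}

\begin{example}
For $n=1$ the only node is $\xi=-1$, and $A,B,C$ are numbers. The values $P_0(\xi),\dots,P_6(\xi)$ are
\[
1,\quad A-1,\quad 1,\quad BA-1,\quad 1,\quad CBA-1,\quad -CBA.
\]
\end{example}

\subsection{Perturbations of the cyclic shift}

Since $N=6n$, every node is an $N$th root of unity. Recall that distinct $N$th roots of unity $\zeta,\zeta'$ satisfy
\begin{equation}\label{eq:roots}
|\zeta-\zeta'|\ge\frac4N,\qquad\prod_{\zeta'\ne\zeta}(\zeta-\zeta')=\frac N\zeta.
\end{equation}
Noferini, Robol and Vandebril \cite{nrv} bound the perturbation of a characteristic polynomial at roots of unity by applying Jacobi's formula and estimating the adjugate through the spectrum of a normal matrix. The next lemma uses the same technique. We need it at the eigenvalues of the normal matrix, and without higher order terms.

\begin{lemma}\label{lem:point}
Let $H$ and $H'$ be complex matrices within distance $N^{-2}$ of $Z$, and let $\zeta^N=1$. Then
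\[
|p_H(\zeta)-p_{H'}(\zeta)|\le2N\norm{H-H'}.
\]
\end{lemma}

\begin{proof}
Let $M=\zeta I-H''$, with $H''$ on the segment from $H$ to $H'$. By Jacobi's formula it suffices to show that the singular values of $\adj M$ have sum at most $2N$. They are the products of $N-1$ of the singular values of $M$.

Since $Z$ is normal, Weyl's inequality lets us label the singular values of $M$ by the roots of unity in such a way that $\sigma_{\zeta'}\le|\zeta-\zeta'|+N^{-2}$. By \eqref{eq:roots},
\[
\Pi:=\prod_{\zeta'\ne\zeta}\bigl(|\zeta-\zeta'|+N^{-2}\bigr)\le N\Bigl(1+\frac1{4N}\Bigr)^{N-1}\le\frac43N.
\]
The product that omits $\sigma_\zeta$ is at most $\Pi$. Each of the others contains the factor $\sigma_\zeta\le N^{-2}$ and is at most $\Pi/(4N)$. The sum is therefore at most $\frac54\Pi<2N$.
\end{proof}

The same values also locate the eigenvalues.

\begin{lemma}\label{lem:locate}
Let $\norm{H-Z}\le N^{-2}$. The eigenvalues of $H$ can be labelled by the $N$th roots of unity so that
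\[
\lambda_\zeta=\zeta\Bigl(1-(1+\theta_\zeta)\frac{p_H(\zeta)}N\Bigr),\qquad|\theta_\zeta|\le\frac13.
\]
\end{lemma}

\begin{proof}
The discs of radius $N^{-2}$ around the roots of unity are disjoint. By the Bauer--Fike theorem and continuity along the segment from $Z$ to $H$, each contains exactly one eigenvalue $\lambda_\zeta$. Using \eqref{eq:roots}, we can write
\[
p_H(\zeta)=(\zeta-\lambda_\zeta)\,\frac N\zeta\prod_{\zeta'\ne\zeta}(1+r_{\zeta'}),\qquad
r_{\zeta'}=\frac{\zeta'-\lambda_{\zeta'}}{\zeta-\zeta'},\qquad|r_{\zeta'}|\le\frac1{4N}.
\]
The reciprocal of the product differs from $1$ by at most $(1-\frac1{4N})^{-(N-1)}-1\le\frac13$.
\end{proof}

\section{Differentiating an approximate algorithm}
\label{sec:diff}

By \eqref{eq:trace}, a Hessenberg eigensolver approximates the number $\tr(CBA)$. The gradient of this number with respect to $C$ is $(BA)^T$. In this section we show that the gradient can be recovered even though the number is known only approximately.

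\subsection{Computation trees}

We use real computation trees \cite{benor,bcs}. A node either applies one of $+,-,\times,/,\sqrt{\ }$ to inputs, real constants and earlier results, or branches on the sign of such a value. Each leaf lists the outputs, and a complex output is given by its real and imaginary parts. No admissible input may lead to a division by zero or to the square root of a negative number. The \emph{cost} of the tree is its depth. Any deterministic algorithm in exact arithmetic with at most $L$ operations and comparisons, such as a shifted QR iteration with a stopping test, is a tree of cost $L$. A tree without branching is a \emph{straight-line program}.

By testing the argument of each square root, which at most doubles the cost, we may assume that square roots are taken only of positive numbers. Consider a tree with one output and an input $z$. The arithmetic operations on the path followed by $z$ form a straight-line program. It defines a function $g_z$ that is real analytic near $z$, and that agrees with the output of the tree at all inputs that follow the same path.

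\begin{lemma}\label{lem:deriv}
There is an absolute constant $c$ with the following property. Let $q$ be a homogeneous cubic polynomial on $\R^d$, and let $\eta\ge0$. Suppose that a tree of cost $L\ge1$ computes a function $f$ with $|f-q|\le\eta$ on $Q=[-1,1]^d$. Then there is a point $z\in Q$ such that
\[
\bigl|\partial_i\partial_j\partial_k(g_z-q)(z)\bigr|\le d^9\,2^{cL}\eta
\]
for all distinct $i,j,k$.
\end{lemma}

We postpone the proof to Section~\ref{sec:prooflem} and first draw the consequence that we need. It uses the theorem of Baur and Strassen \cite{bs}: if a polynomial is computed by a straight-line program with $L$ operations $+,-,\times$, then all its first partial derivatives are computed by such a program with $O(L)$ operations.

\begin{theorem}\label{thm:grad}
Suppose that a tree of cost $L\ge n^2$ computes $\tr(CBA)$ with error at most $\eta$ for all $n\times n$ matrices with entries in $[-1,1]$. Then a straight-line program with $O(L)$ operations $+,-,\times$ computes a bilinear map $M$ such that
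\[
\max_{i,j}\bigl|(M(A,B)-BA)_{ij}\bigr|\le2^{O(L)}\eta
\]
whenever $A$ and $B$ have entries in $[-1,1]$. If $\eta=0$, then $M(A,B)=BA$ for all $A$ and $B$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:deriv} with $d=3n^2$ and $q=\tr(CBA)$, and let $z=(A_0,B_0,C_0)$ be the resulting point. Define the trilinear form
\[
t(A,B,C)=\frac{\partial^3}{\partial s_1\partial s_2\partial s_3}\,g_z(A_0+s_1A,\,B_0+s_2B,\,C_0+s_3C)\Big|_{s=0}.
\]
The same construction applied to $q$ returns $q$. Hence every coefficient of $t-q$ is at most $d^92^{cL}\eta=2^{O(L)}\eta$ in modulus.

To evaluate $t$, we run the program for $g_z$ in the eight-dimensional algebra $\R[s_1,s_2,s_3]/(s_1^2,s_2^2,s_3^2)$ and read off the coefficient of $s_1s_2s_3$. This is Strassen's device for avoiding divisions \cite{strassen}. The constant term of each intermediate result is its value at $z$, which does not depend on $A,B,C$. A reciprocal or a square root is therefore a cubic polynomial in the nilpotent part, with fixed real coefficients. So $t$ is computed with $O(L)$ operations $+,-,\times$.

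By the Baur--Strassen theorem, the same holds for the $n^2$ bilinear forms $M_{ij}=\partial t/\partial C_{ji}$. Since $\partial q/\partial C_{ji}=(BA)_{ij}$, each entry of $M(A,B)-BA$ is a sum of $n^4$ terms of size $2^{O(L)}\eta$. The factor $n^4$ is absorbed because $L\ge n^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:deriv}}
\label{sec:prooflem}

A small function can have a large third derivative only on short intervals, and a short algorithm cannot produce too many intervals. To count them we use a bound of Ben-Or \cite[Theorem 2]{benor}. A subset of $\R^k$ defined by any number of equations and $h$ strict or weak inequalities, all of degree at most two, has at most $2\cdot3^{k+h-1}$ connected components. Counts of this kind have been applied to approximate computations before, for instance by Cucker and Grigoriev \cite{cg}.

Let $U$ be the set of vectors $u=\pm e_i\pm e_j\pm e_k$ with $i<j<k$. It has at most $8d^3$ elements. For $u\in U$ and a threshold $\mu\ge0$, to be chosen below, define
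\[
\mathcal B_u=\bigl\{z\in Q:\ |\partial_u^3(g_z-q)(z)|>\mu\bigr\},
\]
where $\partial_u$ is the derivative along $u$. This set is semialgebraic, and hence measurable.

\begin{lemma}\label{lem:count}
There is a number $\kappa=2^{O(L)}$, depending only on $L$, with the following property. For every $u\in U$, $z_0\in\R^d$ and $\mu\ge0$, the set $\{t:z_0+tu\in\mathcal B_u\}$ is a union of at most $\kappa$ points and intervals, on each of which the path through the tree is constant.
\end{lemma}

\begin{proof}
There are $2^{O(L)}$ paths, so it suffices to treat one of them. On the line, only three inputs depend on $t$. The first three derivatives in $t$ of each intermediate result are obtained from those of its operands with $O(1)$ further operations. These divide only by nonzero quantities.

Introduce one variable for $t$ and one for each of the $O(L)$ values computed in this way. Each operation is described by a polynomial equation of degree at most two and at most one inequality. For example, $a=b/b'$ becomes $ab'=b$ and $b'^2>0$, while $a=\sqrt b$ becomes $a^2=b$ and $a>0$. The branching tests and the condition $z_0+tu\in Q$ add $O(L)$ linear conditions. Since $\partial_u^3q$ is a constant, the inequality that defines $\mathcal B_u$ is quadratic.

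By Ben-Or's bound, the solution set has $2^{O(L)}$ components. Its projection on the $t$ axis is the part of our set that follows the given path, and projecting does not increase the number of components.
\end{proof}

We choose $\mu=(100d^3\kappa)^3\eta$. Let $I$ be one of the intervals of Lemma~\ref{lem:count}, let $g$ be the function of its path, and put $h(t)=(g-q)(z_0+tu)$. On $I$ we have $|h|\le\eta$ and $|h'''|>\mu$. If $I$ contains $t$ and $t+3s$ with $s>0$, the mean value theorem for third differences gives
\[
s^3\mu<|h(t+3s)-3h(t+2s)+3h(t+s)-h(t)|\le8\eta.
\]
For $\eta=0$ this is impossible. For $\eta>0$ it shows that $I$ has length at most $6(\eta/\mu)^{1/3}$. In both cases the set in Lemma~\ref{lem:count} has measure at most $6/(100d^3)$.

Let $u=\pm e_i\pm e_j\pm e_k$. Every $z\in Q$ can be written uniquely as $z_0+tu$ with $(z_0)_i=0$, and this change of variables preserves volume. The coordinates $j$ and $k$ of $z_0$ lie in $[-2,2]$ and the others lie in $[-1,1]$, so $z_0$ ranges over a box of $(d-1)$-dimensional volume $2^{d+1}$. Fubini's theorem gives
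\[
\operatorname{vol}\Bigl(\bigcup_{u\in U}\mathcal B_u\Bigr)\le8d^3\cdot2^{d+1}\cdot\frac6{100d^3}<2^d.
\]
Hence some $z\in Q$ lies in no $\mathcal B_u$. The polarization identity
\[
\partial_i\partial_j\partial_k=\frac1{48}\sum_{a,b,b'\in\{-1,1\}}abb'\,(a\partial_i+b\partial_j+b'\partial_k)^3
\]
bounds each mixed derivative of $g_z-q$ at $z$ by $\mu/6$. This proves Lemma~\ref{lem:deriv}.

\section{Arithmetic complexity}
\label{sec:arith}

We say that $\hat\lambda_1,\dots,\hat\lambda_N$ have \emph{backward error} $\epsilon$ for $H$ if they are the eigenvalues, with multiplicities, of $H+\Delta$ for some complex matrix with $\norm\Delta\le\epsilon$. No structure is required of $\Delta$. If each eigenvalue of $H$ is moved by at most $\epsilon$, the resulting numbers have backward error $\epsilon$, as one sees by changing the diagonal of a Schur form. Our lower bounds thus also apply to algorithms with a small forward error.

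\subsection{Lower bounds}

\begin{theorem}\label{thm:lower}
Let $N=6n$, and consider a tree of cost $L$ with inputs in $\Hs_N$.
\begin{enumerate}
\item If it computes the coefficients of the characteristic polynomial, then real $n\times n$ matrices can be multiplied with $O(L+n^2)$ operations $+,-,\times$.
\item If it computes eigenvalues with backward error $\epsilon\le\frac12N^{-2}$, then $n\times n$ matrices with entries in $[-1,1]$ can be multiplied with $O(L+n^2)$ operations $+,-,\times$ and entrywise error at most $2^{O(L+n^2)}\epsilon$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

\begin{proof}
Let $A,B,C$ have entries in $[-1,1]$, and put $\delta=N^{-3}$. By Theorem~\ref{thm:enc}, the matrix $H=H(\delta A,\delta B,\delta C)$ satisfies $\norm{H-Z}\le2\delta n=\frac13N^{-2}$, so it lies in $\Hs_N$. We form $H$ and run the tree on it. Let $\hat p=p_H$ in the first case, and $\hat p(x)=\prod_j(x-\hat\lambda_j)$ in the second. With $O(n^2)$ further operations we compute
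\begin{equation}\label{eq:f}
f=-\frac1{n\delta^3}\re\sum_{\xi^n=-1}\hat p(\xi).
\end{equation}
In the first case $f=\tr(CBA)$ by \eqref{eq:trace}. In the second case $\hat p=p_{H+\Delta}$ with $\norm{H+\Delta-Z}\le N^{-2}$, and Lemma~\ref{lem:point} gives
\begin{equation}\label{eq:ferr}
|f-\tr(CBA)|\le2N\epsilon\,\delta^{-3}=2N^{10}\epsilon.
\end{equation}
Both claims now follow from Theorem~\ref{thm:grad}.
\end{proof}

\begin{remark}
The proof uses only the values of $p_H$ at $n$ fixed points. Evaluating a Hessenberg determinant at one point takes $O(N^2)$ operations by \eqref{eq:rec}, but evaluating it at $N/6$ points is already as hard as a matrix product.
\end{remark}

\subsection{The exponents}

The factor $2^{O(L+n^2)}$ is harmless when the accuracy enters the cost through $\log\log(1/\epsilon)$, as it does in \cite{panchen}. We formalize this regime as follows.

\begin{definition}\label{def:exp}
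Each of the following numbers is the infimum of the $\tau\ge2$ for which the stated trees exist in every order.
\begin{enumerate}
\item $\omega_\chi$: trees of cost $O(N^\tau)$ that compute the characteristic polynomial of a real upper Hessenberg matrix.
\item $\omega_H$: for every fixed $k$, trees of cost $O(N^\tau)$ that compute the eigenvalues of a real upper Hessenberg matrix of norm at most $2$ with backward error $2^{-N^k}$.
\item $\omega_a$: for every fixed $k$, trees of cost $O(n^\tau)$ that multiply $n\times n$ matrices with entries in $[-1,1]$ with entrywise error $2^{-n^k}$.
\end{enumerate}
The implied constants may depend on $k$.
\end{definition}

Clearly $\omega_a\le\omega$, and we know of no better bound for $\omega_a$. The upper bounds that match Theorem~\ref{thm:lower} are standard in spirit. We include the proof because the products that it uses may be inexact.

It relies on two published results, in which $\norm{\cdot}_1$ is the sum of the moduli of the coefficients. Let $p$ be monic of degree $N$ with all its roots in the unit disc. For $b\ge N\log N$, Pan's algorithm \cite{pan} computes numbers $z_j$ with $\norm{p-\prod_j(x-z_j)}_1\le2^{-b}\norm p_1$, using $O(N\log^2N(\log^2N+\log b))$ arithmetic operations and comparisons. By Ostrowski's theorem \cite[Chapter VIII]{bhatia}, if $\tilde p$ is monic of degree $N$ and $\norm{p-\tilde p}_1\le\eta\le1$, then the roots of $p$ and $\tilde p$ can be matched within $O(N^2\eta^{1/N})$.

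\begin{lemma}\label{lem:upper}
We have $\omega_\chi\le\omega$ and $\omega_H\le\omega_a$.
\end{lemma}

\begin{proof}
The numbers $g_{ij}$ in \eqref{eq:rec} cost $O(N^2)$ operations. We regard the $P_j$ as coefficient vectors of length $N+1$, pad the range of indices to a power of two, and solve \eqref{eq:rec} recursively.

To process a range of $2s$ indices, we first process its left half. We then form the contributions of this half to the sums in \eqref{eq:rec} for the right half, which is a product of an $(N+1)\times s$ matrix and an $s\times s$ matrix. Finally we process the right half. When a single index $j$ is reached, its sum is complete and $P_j$ costs $O(N)$ more operations. For each power of two $s$ there are $O(N^2/s^2)$ products of $s\times s$ matrices. If each costs $O(s^\tau)$ with $\tau>2$, the total is $O(N^\tau)$. This proves the first inequality.

For the second, let $\omega_a<\tau<3$ and replace $H$ by $H/4$. Then $|g_{ij}|\le1$, and induction gives $\norm{P_j}_1\le3^j$. For $s<N^{\tau-2}$ we multiply in the classical way, at a total cost of $O(N^\tau)$. For larger $s$ we divide the coefficient vectors by $4^N$ and use products with error $2^{-s^{k'}}$, where $k'$ is a large constant. In each computed $P_j$ we reset the coefficients of degree at least $j$ to their known values, which cannot increase the error.

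The errors $\epsilon_j$ of the computed $P_j$, measured in $\norm{\cdot}_1$, satisfy
\[
\epsilon_j\le r+2\sum_{u<j}\epsilon_u,\qquad r=O\bigl(N^2\,4^N\,2^{-N^{(\tau-2)k'}}\bigr).
\]
Thus $\epsilon_j\le3^jr$. For large $k'$ and $N$, this also shows inductively that the scaled vectors have entries in $[-1,1]$, as the approximate products require. By increasing $k'$ we obtain $p_H$ with error $2^{-b}$, where $b$ is any prescribed power of $N$.

The roots of $p_H$ have modulus at most $\frac12$, so for large $b$ the computed polynomial has its roots in the unit disc. Pan's algorithm and Ostrowski's theorem then give the eigenvalues of $H$ with error $O(N^22^{-b/N})$, at a further cost of $O(N\log^4N)$.
\end{proof}

\begin{corollary}\label{cor:exp}
We have $\omega_\chi=\omega$ and $\omega_H=\omega_a$. Both equalities remain true if the Hessenberg matrices are restricted to $\Hs_N$.
\end{corollary}

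\begin{proof}
The first item of Theorem~\ref{thm:lower} gives $\omega\le\omega_\chi$. Now let $\tau>\omega_H$ and fix $k$. We apply the second item with $\epsilon=2^{-N^{k'}}$, where $k'>\max\{k,\tau\}$. This multiplies matrices in $O(n^\tau)$ operations with error $2^{O(N^\tau)-N^{k'}}$, which is below $2^{-n^k}$ for large $n$. Hence $\omega_a\le\omega_H$. Only inputs in $\Hs_N$ were used, and Lemma~\ref{lem:upper} gives the reverse inequalities.
\end{proof}

\subsection{Rank-one updates of a Schur form}

Given the eigendecomposition of a symmetric matrix, the eigenvalues after a rank-one change can be found in quadratic time \cite{bns}. A Schur form of a nonsymmetric matrix gives no such advantage, even when a single entry changes.

\begin{corollary}\label{cor:schur}
Theorem~\ref{thm:lower} remains true with $N=4n$ if $\Hs_N$ is replaced by the set of matrices $T+e_Ne_1^T$, with $T$ real, strictly upper triangular and of norm at most $2$.
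\end{corollary}

\begin{proof}
For $A,B,C$ with entries in $[-1,1]$, let
\[
T=\begin{bmatrix}S_n^T&C/n&0&0\\0&0&B/n&0\\0&0&0&A/n\\0&0&0&S_n^T\end{bmatrix}.
\]
Then $\norm T\le2$. Since $T$ is nilpotent, the determinant formula for a rank-one change gives
\[
\det(xI-T-e_Ne_1^T)=x^N-\sum_{k=0}^{N-1}(e_1^TT^ke_N)\,x^{N-1-k}.
\]
The entry $e_1^TT^ke_N$ is the sum of $n^{-3}(CBA)_{ij}$ over the pairs with $(i-1)+3+(n-j)=k$. For $k=n+2$ it equals $n^{-3}\tr(CBA)$.

Each coefficient of the characteristic polynomial is, up to sign, a sum of at most $2^N$ principal minors. A perturbation of norm $\epsilon\le1$ therefore changes it by $2^{O(N)}\epsilon$. The coefficients are obtained from the eigenvalues in $O(N^2)$ operations, and Theorem~\ref{thm:grad} applies.
\end{proof}

\section{Bit complexity}
\label{sec:bit}

Floating point algorithms such as that of \cite{bgks} have a cost that is polynomial in $\log(1/\epsilon)$. For these the error bound of Theorem~\ref{thm:lower} gives no information, so we compare with triangle problems instead, as in \cite{musco}. Triangles in a graph with $m$ vertices can be counted with one matrix product \cite{ir}, and we know of no method with a smaller exponent for dense graphs, even for detection. Detection is also subcubically equivalent to Boolean matrix multiplication \cite{vw}.

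In this section the inputs are matrices in $\Hs_N$ whose entries are binary fractions with $O(\log N)$ digits. The eigensolver is used once, as a black box, so it may be randomized. We denote its running time by $T(N)$, and we assume that $m\ge3$.

\subsection{Counting triangles}

\begin{corollary}\label{cor:count}
If eigenvalues with backward error $N^{-12}$ can be computed in time $T(N)$, then the triangles of a graph with $m$ vertices can be counted in time $T(6m)+m^2(\log m)^{O(1)}$.
\end{corollary}

\begin{proof}
Let $G$ be the adjacency matrix, so that the number of triangles is $\frac16\tr G^3$. We take $n=m$ and $A=B=C=G$ in the proof of Theorem~\ref{thm:lower}, with $\delta$ a power of two in $(\frac12N^{-3},N^{-3}]$. The entries of $H$ then have $O(\log N)$ digits.

We round the computed eigenvalues and the nodes to $O(\log N)$ digits. In each product $\hat p(\xi)$, this amounts to moving the eigenvalues slightly, and we may assume that the backward error stays below $2N^{-12}$. As in \eqref{eq:ferr}, the number $f$ in \eqref{eq:f} is then within $32N^{-2}$ of $\tr G^3$.

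Lemma~\ref{lem:point}, applied with $H'=Z$, gives $|\hat p(\xi)|\le1$. Floating point arithmetic with $O(\log N)$ digits therefore evaluates each product with error at most $N^{-11}$, which changes $f$ by at most $8N^{-2}$. Since $N\ge18$, the nearest integer to the result is $\tr G^3$.
\end{proof}

\subsection{The spectral radius}

The last reduction used all the eigenvalues. We now arrange that the outermost one decides the answer. Let $\rho(H)$ denote the spectral radius.

\begin{theorem}\label{thm:radius}
Suppose that in time $T(N)$ one can approximate $\rho(H)$ within $N^{-17}$, or decide whether $\rho(H)<1$. Then one can decide whether a graph with $m$ vertices contains a triangle in time $T(N)+m^2(\log m)^{O(1)}$, for some $N\le24m$.
\end{theorem}

\begin{proof}
By adding isolated vertices we may assume that $m\ge4$ is a power of two. Put $n=2m$ and $N=12m$, so that $N\ge48$. The nodes are $\xi_k=e^{\mathrm i\pi(2k-1)/n}$ for $k=1,\dots,m$, together with their conjugates. Let $F$ be the real $n\times n$ matrix whose $k$th row is
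\[
\frac1n\bigl(v(\xi_k)^*+v(\bar\xi_k)^*\bigr),\qquad k=1,\dots,m,
\]
and whose other rows are zero. By orthogonality, $\norm F\le1$ and $Fv(\xi_k)=Fv(\bar\xi_k)=e_k$.

Let $G$ be the adjacency matrix, padded with zeros to order $n$. Then $t_k=(G^3)_{kk}$ is twice the number of triangles through the vertex $k$. With $\delta=N^{-5}$ and $\alpha=\frac14N^{-2}$, define
\[
H_0=H(\delta GF,\,\delta G,\,\delta F^TG)-\alpha e_1(e_{5n}+e_N)^T.
\]
The product $GF$ consists of $m$ discrete Fourier transforms. Since the fast Fourier transform is stable \cite[Chapter 24]{higham}, in time $m^2(\log m)^{O(1)}$ we can compute a real Hessenberg matrix $H$ with $O(\log N)$ digits per entry and $\norm{H-H_0}\le N^{-18}$.

Write $Z_\alpha=Z-\alpha e_1(e_{5n}+e_N)^T$. By Theorem~\ref{thm:enc},
\[
\norm{H-Z_\alpha}\le2\delta m+N^{-18}\le\tfrac15N^{-4},\qquad\norm{H-Z}\le\tfrac12N^{-2}.
\]
We locate the eigenvalues $\lambda_\zeta$ of $H$ by Lemma~\ref{lem:locate}, in two cases.
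\begin{itemize}
\item Suppose that $\zeta$ is not a node. Then $y=\zeta^n$ is a sixth root of unity other than $-1$, so $1\le|1+y|\le2$ and $|\arg(1+y)|\le\pi/3$. Theorem~\ref{thm:enc} gives $p_{Z_\alpha}(\zeta)=\alpha(1+y)$, and Lemma~\ref{lem:point} gives
\[
p_H(\zeta)=\alpha(1+y)+r,\qquad|r|\le\tfrac25N^{-3}\le\frac\alpha{16}.
\]
Thus $\lambda_\zeta=\zeta(1-s)$, where $s=(1+\theta_\zeta)p_H(\zeta)/N$ satisfies
\[
\re s\ge\frac1N\Bigl(\frac\alpha6-\frac\alpha{12}\Bigr)=\frac\alpha{12N},\qquad|s|\le\frac{3\alpha}N.
\]
It follows that $|\lambda_\zeta|^2=1-2\re s+|s|^2<1$.

\item Suppose that $\zeta$ is $\xi_k$ or $\bar\xi_k$. Theorem~\ref{thm:enc} gives $p_{H_0}(\zeta)=-\delta^3t_k$, and Lemma~\ref{lem:point} shows that $p_H(\zeta)$ differs from this by at most $2N^{-17}$. Hence
\[
\bigl|\lambda_\zeta/\zeta-1-(1+\theta_\zeta)t_kN^{-16}\bigr|\le3N^{-18}.
\]
\end{itemize}

If the graph has no triangle, then every $t_k$ is zero and $\rho(H)\le1+3N^{-18}$. Otherwise some $t_k$ is at least $2$, and
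\[
\rho(H)\ge1+\tfrac43N^{-16}-3N^{-18}\ge1+N^{-16}.
\]
An approximation within $N^{-17}$ distinguishes the two cases. Alternatively, choose a binary fraction $\gamma\in[1-2N^{-17},1-N^{-17}]$ with $O(\log N)$ digits. Then $\gamma H\in\Hs_N$, and $\rho(\gamma H)<1$ exactly when there is no triangle.
\end{proof}

\section{Conclusions}
\label{sec:conc}

We have shown that, for nonsymmetric matrices, the Hessenberg form does not lower the exponent of the eigenvalue problem. The characteristic polynomial is equivalent to exact matrix multiplication, and the eigenvalues at high accuracy are equivalent to matrix multiplication at high accuracy. The quadratic cost of the unitary case does not extend to a neighbourhood of radius $N^{-2}$ of a single orthogonal matrix, unless matrix multiplication at high accuracy takes nearly quadratic time.

Two questions about the model remain. We do not know whether $\omega_a=\omega$. For algorithms whose cost is polynomial in $\log(1/\epsilon)$, our lower bound is in terms of triangle problems rather than the full matrix product.

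It would also be of interest to apply Theorem~\ref{thm:grad} to other iterative computations with few outputs. It gives a lower bound for any problem from which $\tr(CBA)$ can be recovered to high accuracy.

\end{document}
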